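\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{rmk}[thm]{Remark}
\newcommand{\PP}{\mathbf P}
\newcommand{\cF}{\mathcal F}
\newcommand{\cB}{\mathcal B}
\newcommand{\cD}{\mathcal D}
\newcommand{\cO}{\mathcal O}
\newcommand{\Ann}{\operatorname{Ann}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\statement}[2]{\par\bigskip\noindent{\bf #1} {\it #2}\par\bigskip}
\title{\bf Subvarieties of genus zero and rational normal curves on general projective hypersurfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{quote}
{\small{\bf Abstract.} We prove that there is an absolute constant $C$ with the following property. On a very general hypersurface $X_d\subset\PP^n$ of degree $d\geq n+C(n-k)^{1/5}$, a subvariety of dimension $k\geq1$ has geometric genus zero if and only if it is covered by rational normal curves. These curves have degree at most $(n-k-3)/(d-n-1)$. In particular, this describes the subvarieties of genus zero of every dimension as soon as $d\geq n+Cn^{1/5}$.}
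\end{quote}

\section{Introduction}

By a theorem of Clemens [C1], a very general hypersurface $X_d\subset\PP^n$, $n\geq3$, of degree $d\geq2n-1$ carries no rational curve. Ein [E] turned to subvarieties $Y$ of any dimension $k$ and to their geometric genus $p_g(Y)$, the number of independent holomorphic $k$-forms on a desingularization. He showed that $p_g(Y)>0$ when $d\geq2n-k$, and Voisin [V] gained one unit for $k\leq n-3$. One step lower, the lines of $X_d$ sweep out a $k$-fold of genus zero. Pacienza [P] showed that nothing else appears.

\statement{Theorem (Pacienza).}{If $d=2n-2-k$ and $1\leq k\leq n-5$, every $k$-fold of geometric genus zero on a very general $X_d\subset\PP^n$ is a component of the union of the lines of $X_d$.}

The range was then widened considerably in [CR].

\statement{Theorem (Clemens--Ran).}{If $d\geq n+1+\lfloor(n-k)/2\rfloor$ and $d(d+1)/2\geq3n-1-k$, every $k$-fold of geometric genus zero on a very general $X_d\subset\PP^n$ lies in the union of the lines of $X_d$.}

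Abe [A] later improved on this theorem, and Bastianelli and Pacienza [BP] extended it to complete intersections. For $k=1$, Riedl and Yang [RY] proved that all rational curves are lines when $d\geq(3n+1)/2$, and Coskun and Riedl [CoR] reached $d\geq3n/2$. As far as we know, each of these works needs $d-n$ to be at least a fixed positive multiple of $n-k$. When $d$ comes closer to $n$, rational normal curves of higher and higher degree show up, and the question asked in [P] takes the following form.

\statement{Question.}{On a very general hypersurface of degree $d\geq n+2$ in $\PP^n$, is every positive-dimensional subvariety of geometric genus zero covered by rational normal curves?}

We answer it when $d-n$ is at least a constant times the fifth root of $n-k$.

\statement{Theorem.}{There is an absolute constant $C$ such that the following holds. Let $1\leq k\leq n-1$, and let $X_d\subset\PP^n$ be a very general hypersurface of degree
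$$d\geq n+C\,(n-k)^{1/5}.$$
Then a $k$-dimensional subvariety $Y\subset X_d$ has $p_g(Y)=0$ if and only if it is covered by rational normal curves of degree at most $(n-k-3)/(d-n-1)$.}

A rational normal curve of degree $\delta$ is understood to span a $\PP^\delta$, and the covering curves are contained in $Y$. The degree bound is less than $2$ exactly when $2d\geq3n-k$. In that case $n-k\leq2(d-n)$, so the hypothesis holds once $d-n$ exceeds a constant. This gives the second part of the following statement.

\statement{Corollary.}{(i) If $d\geq n+Cn^{1/5}$, a positive-dimensional subvariety of a very general $X_d\subset\PP^n$ has geometric genus zero if and only if it is uniruled, if and only if it is covered by rational normal curves.

(ii) There is an absolute constant $C'$ such that, if $2d\geq3n-k$ and $d\geq n+C'$, every $k$-fold of geometric genus zero on a very general $X_d\subset\PP^n$ is covered by lines.}

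The proof gives a very large value of $C$, which we do not try to optimize. It does not settle the Question for $n+2\leq d<n+C(n-k)^{1/5}$. In particular it says nothing on the case $k=n-4$, $d=n+2$ left open in [P]. Remark \ref{limit} explains where the exponent $1/5$ comes from.

All hypersurfaces are complex, and subvarieties are irreducible.

\section{Preliminaries and outline of the proof}

\noindent{\bf Notation.}

\noindent $V:=\mathbb C^{n+1}$, $\PP^n$ is the space of lines in $V$, and $b:=d-n-1$;\\
$S^j:=\Sym^jV^*$, and $S^j_x$ is the space of forms vanishing at $x$;\\
$S_j:=(S^j)^*$, and $x^j\in S_j$ is evaluation at $x$;\\
$Pw\in S_{j-p}$, for $P\in S^p$ and $w\in S_j$, is defined by $\langle Pw,G\rangle=\langle w,PG\rangle$;\\
$\Ann_i(U):=\{\theta\in S^i:\theta U=0\}$, for a subspace $U\subset S_j$;\\
$D\geq D'$ means that $D-D'$ is linearly equivalent to an effective divisor.
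\smallskip

All divisors have integer coefficients, since we need sections of the canonical bundle itself and not of a multiple.

Let $W\subset S_d$, and let $P\in S^{d-i}$ be general. Since $P:W\to S_i$ has the largest possible rank, every $P'\in S^{d-i}$ maps its kernel into its image. Hence
\begin{equation}\label{generic}
(PW)^\perp\subset\Ann_i\bigl(\ker P|_W\bigr).
\end{equation}
This use of a general multiplier comes from [V], [P], [C2] and [CR].

\subsection{Positivity of heights}

Let $T$ be a smooth projective variety over an algebraically closed field of characteristic zero. Let $y:T\to\PP^n$ be a morphism and $H:=y^*\cO(1)$. An object is {\it constant} if it is defined over the ground field, and {\it over $T$} if it is defined over the function field of $T$. Thus $y$ is a point over $T$.

A subspace $U$ over $T$ of a constant vector space extends to a saturated subsheaf of a trivial bundle. The {\it height} $h(U)$ is the opposite of the first Chern class of this sheaf. Taking determinants gives, for any constant linear map $\phi$,
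\begin{equation}\label{heights}
\begin{gathered}
h(U)=h(U^\perp)\geq0,\qquad h(U)\geq h(\ker\phi|_U)+h(\phi U),\\
h(U)+h(U')\geq h(U\cap U')+h(U+U').
\end{gathered}
\end{equation}

Let $\Gamma\subset\PP^n$ be a closed set over $T$, of pure dimension $e$. We write $c(\Gamma)$ for the height of the line spanned by its Chow form, as in transcendence theory [Ph]. Equivalently, $c(\Gamma)$ is obtained by cutting the closure of $\Gamma$ in $T\times\PP^n$ with $e+1$ hyperplanes and pushing forward to $T$. For instance $c(y)=H$.

A general constant projection to $\PP^q$, $q>e$, does not change $c(\Gamma)$. If $e\geq1$, cutting $\Gamma$ with a general constant hypersurface of degree $p$ multiplies $c(\Gamma)$ by $p$. Indeed, it takes at least two conditions for the centre to meet a given $e$-fold, or for the hypersurface to contain one, so neither happens along a divisor of $T$. Finally, if $\Xi$ is finite, a symmetric polynomial expression of degree $a$ in each point of $\Xi$ defines a section of $a\,c(\Xi)$.

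\begin{lem}\label{chow}
(i) If $1\leq e\leq4$ and $\Lambda\subset V$ is the span of $\Gamma$, then $h(\Lambda)\leq32\,c(\Gamma)$.

(ii) Let $\Gamma$ be a curve through $y$. If a constant hypersurface of degree $d$ contains $y$ but no component of $\Gamma$, then $H\leq d\,c(\Gamma)$.

(iii) Let $\Gamma_1$ be a geometric component of $\Gamma$, and let $f:T'\to T$ be a smooth projective model of its field of definition. Then $c(\Gamma_1)\leq f^*c(\Gamma)$. If $K_{T'}+f^*D\geq0$, then $K_T+D+c(\Gamma)\geq0$.
\end{lem}

\begin{proof}
(i) Let $\Xi$ be the intersection of $\Gamma$ with $e$ general constant quadrics. By B\'ezout's theorem $\Xi$ spans $\Lambda$. For a constant quadric $Q$, the sum
$$\sum_{I\subset\Xi,\ |I|=\dim\Lambda}\Bigl(\bigwedge_{x\in I}x\Bigr)^{2}\prod_{x\notin I}Q(x)$$
is a section of $2c(\Xi)-2h(\Lambda)$. Over the algebraic closure of the function field, choose a basis $I\subset\Xi$ and a quadric that vanishes on $I$ and at no other point of $\Xi$. For this quadric exactly one term is nonzero. So the sum is a nonzero polynomial in $Q$, and it is nonzero for a general constant $Q$. Hence $h(\Lambda)\leq2h(\Lambda)\leq2^{e+1}c(\Gamma)$.

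(ii) The hypersurface cuts on the closure of $\Gamma$ the graph of $y$ plus an effective cycle. Cut with a general hyperplane and push forward.

(iii) On $T'$ the Chow form of $\Gamma$ is a product $\chi_1\chi_2$, where $\chi_1$ is the Chow form of $\Gamma_1$. This gives the first assertion. For constant linear spaces $\Sigma_1,\Sigma_2$ of codimension $e+1$, the product $\chi_1(\Sigma_1)\chi_2(\Sigma_2)$ is a section of $f^*c(\Gamma)$. The points of a general fibre of $f$ correspond to distinct components of $\Gamma$. Take $\Sigma_1$ general, and take $\Sigma_2$ meeting one of these components and no other component of $\Gamma$. The section then vanishes at all points of that fibre except one. So its product with a nonzero section of $K_{T'}+f^*D$ has nonzero trace.
\end{proof}

For curves we need one more estimate. Its point is that the coefficient of $c(\Gamma)$ does not depend on the degree or on the span.

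\begin{lem}\label{convert}
Let $\Gamma$ be a geometrically irreducible curve of degree $\delta$ through $y$, whose span $\Lambda$ is a subbundle of rank $r+1$. Put $E=(\Lambda/y)^*$ and $\rho=3\delta-r$. For any vector bundle $\mathcal V$ on $T$,
$$H^0(\mathcal V\otimes\Sym^\rho E)\neq0\quad\Longrightarrow\quad H^0\bigl(\mathcal V\otimes\cO(9c(\Gamma)-2h(\Lambda)-H)\bigr)\neq0.$$
\end{lem}

\begin{proof}
Let $\varphi$ be a nonzero section of $\mathcal V\otimes\Sym^\rho E$. Let $\Xi$ be the set of $3\delta$ points cut on $\Gamma$ by a general constant cubic $G$. It spans $\Lambda$, and the monodromy of the cubic sections of $\Gamma$ is the full symmetric group [ACGH, Ch.~III, \S1]. So any $r$ points of $\Xi$ form a basis of $\Lambda/y$. For a constant linear form $\ell$ and a constant quadric $Q$, set
$$\tau=\sum_{I\subset\Xi,\ |I|=r}\varphi\Bigl(\prod_{x\notin I}x\Bigr)\Bigl(y\wedge\bigwedge_{x\in I}x\Bigr)^{2}\prod_{x\in I}\ell(x)\prod_{x\notin I}Q(x).$$
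This has degree $3$ in each point of $\Xi$, and $c(\Xi)=3c(\Gamma)$. So $\tau$ is a section of $\mathcal V\otimes\cO(9c(\Gamma)-2h(\Lambda)+2H)$. Along the reduced divisor $G(y)=0$ one of the points $x$ equals $y$, and every term vanishes. We may therefore divide by $G(y)$, and it remains to make $\tau$ nonzero.

View $\varphi$ as a polynomial of degree $\rho$ on $\Lambda/y$. The directions in which a nonconstant polynomial has zero derivative form a proper subspace, and such a subspace contains fewer than $r$ points of $\Xi$. So we can differentiate $\varphi$ successively along $\rho$ distinct points of $\Xi$ without killing it. Let $I$ be the set of the other $r$ points. If $Q$ vanishes on $I$ and nowhere else on $\Xi$, and $\ell$ is general, then the term indexed by $I$ is the only nonzero one. Hence $\tau\neq0$ for general constant $\ell$ and $Q$.
\end{proof}

\subsection{The vertical tangent space and Ein's bound}\label{ein}

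We use the variational setting of [E], [V] and [P]. A {\it family} consists of
\begin{itemize}
\item an equivariant \'etale map $B=GL(V)\times B_0\to S^d$;
\item an equivariant smooth projective morphism $\mathcal Y\to B$;
\item an equivariant map $y:\mathcal Y\to\PP^n$ sending each fibre birationally onto a $k$-dimensional subvariety of the corresponding hypersurface.
\end{itemize}
We write $Y\to X$ for the geometric generic member. Every construction below is made over $B_0$ and then translated by $GL(V)$. We shrink $B_0$ and replace it by \'etale covers without comment.

Let $\cF=\ker dy\subset T_{\mathcal Y}$. By equivariance $dy$ is surjective. On $Y$ the sheaf $\cF$ embeds in $S^d\otimes\cO_Y$, with image in $S^d_y$. The conormal space $W=\cF^\perp\subset S_d$ has dimension $n-k$ and contains $y^d$, and
\begin{equation}\label{adj}
K_Y+(n+1)H=-c_1(\cF)\geq h(W).
\end{equation}
The space $S^d_y$ has height $dH$ and is spanned by lines of height at most $H$. Adding $n-k-1$ of them to $\cF$, we get $h(W)\geq(d-n+k+1)H$ from (\ref{heights}). Thus $K_Y\geq(d-2n+k)H$, which is Ein's bound.

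So for $d\geq2n$ neither condition in the Theorem is ever satisfied. From now on we assume
$$n+C(n-k)^{1/5}\leq d<2n,$$
with $C$ sufficiently large. In particular $n$ and $b$ are as large as we wish.

\subsection{The plan of the proof}

Call a curve {\it small} if it is irreducible of degree at most $n/10$. We will prove two statements about a family.

\statement{Proposition A.}{If $p_g(Y)=0$, then the image of the generic point of $Y$ lies on a small curve contained in $X$.}

\statement{Proposition B.}{The small curves of $X$ are rational normal curves. If the image of $Y$ lies in their union and $p_g(Y)=0$, then this image is covered by small curves.}

They imply the Theorem. Suppose that the very general hypersurface contains a $k$-fold of genus zero that is not covered by small curves. Both conditions are constructible on the relative Hilbert scheme, which has countably many components. So such $k$-folds are parametrized by a variety dominating $S^d$. Take a general slice $B_0$ of dimension $\dim S^d-\dim GL(V)$ in it, desingularize, and translate by $GL(V)$. We get a family contradicting the two propositions.

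Next, rational normal curves of degree $\delta$ depend on $(\delta+1)(n+1)-4$ parameters and impose $\delta d+1$ conditions. If those on a general hypersurface cover a $k$-fold, then $n-4-\delta b\geq k-1$, which is the stated bound. Conversely, a uniruled variety has genus zero.

Proposition A is the main step. By (\ref{adj}) we would be done if $h(W)$ were almost $dH$. When we cannot show this, we find a closed set $\Gamma\ni y$ of positive dimension such that $h(W)$ contains a large multiple of $c(\Gamma)$. We then let a subspace of the span of $\Gamma$ vary along with $y$. This enlarges $W$, and it exchanges the multiple of $c(\Gamma)$ for a multiple of $H$. After about $\log n$ exchanges, $\Gamma$ must be a curve with a component in $X$. Attaching a linear space to $y$ and lifting to a Grassmannian goes back, for lines, to [V], [P] and [CR]; planes are used in [LZ].

\section{Conormal spaces and auxiliary subvarieties}

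\subsection{Three lemmas on annihilators}

The first lemma is an application of the B\'ezoutian of Scheja and Storch [SS].

\begin{lem}\label{separate}
Let $x$ be an isolated common zero of forms $f_1,\dots,f_q$ on $\PP^q$, over an algebraically closed field. Let $\nu=\sum(\deg f_a-1)\leq j$. Then there is a form $\theta$ of degree $j$, with $\theta(x)\neq0$, having the following property. If a functional $w$ of degree $j$ is killed by all the $f_a$, and by some form $P$ with $P(x)\neq0$ and $\deg P\leq j-\nu$, then $\langle w,\theta\rangle=0$.
\end{lem}

\begin{proof}
Take $x=(1,0,\dots,0)$. Let $R$ be the local algebra at $t=0$ of the equations $f_a(1,t)=0$. Write
$$f_a(X)-X_0^{\deg f_a}f_a(1,t)=\sum_{a'=1}^qM_{aa'}(X,t)(X_{a'}-t_{a'}X_0),$$
with $M_{aa'}$ homogeneous of degree $\deg f_a-1$ in $X$. Let $\Theta=\det(M_{aa'})\in R[X]$. By Cramer's rule $(X_a-t_aX_0)\Theta\in(f_1,\dots,f_q)R[X]$. Hence $P\Theta\equiv P(1,t)X_0^{\deg P}\Theta$ modulo this ideal. Since $P(1,t)$ is a unit of $R$, we get $\langle w,X_0^{j-\nu}\Theta\rangle=0$ in $R$.

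Setting $X=x$ gives $f_a(1,t)=\sum M_{aa'}(x,t)t_{a'}$. By Wiebe's lemma [W], the determinant of such a matrix generates the socle of the complete intersection $R$. So $\Theta(x)\neq0$. We obtain $\theta$ by applying to $X_0^{j-\nu}\Theta$ a linear form on $R$ that does not kill $\Theta(x)$.
\end{proof}

Let $\pi:\PP^n\dashrightarrow\PP^q$ be a linear projection and $J\subset S^i$ a subspace. We denote by $Z_\pi(J)\subset\PP^q$ the zero set of those forms in $J$ that come from $\PP^q$.

\begin{lem}\label{drop}
Let $U\subset S_j$ and $J\subset\Ann_i(U)$ be subspaces over $T$. Let $\Gamma$ be a closed set over $T$, of pure dimension $e<q$ and degree $\delta$. Assume that, for a general projection $\pi$ to $\PP^q$,

(a) $\pi(\Gamma)\subset Z_\pi(U^\perp)$;

(b) every component of $\pi(\Gamma)$ is a component of $Z_\pi(J)$.

\noindent If $p\geq1$ and $(e+1)p+qi\leq j$, then $\dim U\geq p^e\delta$ and $h(U)\geq p^{e+1}c(\Gamma)$.
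\end{lem}

\begin{proof}
Take $\pi$ general and constant, and take general constant forms $G_1,\dots,G_e$ of degree $p$ on $\PP^q$. Restrict $U$ to the forms on $\PP^q$. Let $N$ be the subspace of this restriction killed by $G_1,\dots,G_e$. By (\ref{heights}), $h(U)\geq h(N)$.

These forms cut on $\pi(\Gamma)$ a set $\Xi$ of $p^e\delta$ points, with $c(\Xi)=p^ec(\Gamma)$. Let $x\in\Xi$. By (a), $x^j\in N$. By (b), $x$ is an isolated zero of $G_1,\dots,G_e$ together with $q-e$ suitable elements of $J$, and all these forms kill $N$. Lemma \ref{separate} gives a form $\theta_x$, with $\theta_x(x)\neq0$, orthogonal to $\ker G|_N$ for every $G$ of degree $p$ with $G(x)\neq0$. In particular $\theta_x$ vanishes at the other points of $\Xi$. So the $x^j$ are independent, and $\dim U\geq p^e\delta$.

Let $N_0\subset N$ be the sum of the kernels of all constant forms of degree $p$ vanishing nowhere on $\Xi$. It is orthogonal to each $\theta_x$, so it contains no $x^j$. Choose an open set $T^\circ\subset T$ on which $N$ and $N_0$ are subbundles, the points of $\Xi$ stay distinct, and no $x^j$ lies in the fibre of $N_0$.

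Now let $G_0$ be a general constant form of degree $p$. The section $\prod_{x\in\Xi}G_0(x)$ defines a divisor $D$ of class $p^{e+1}c(\Gamma)$. These divisors have no fixed component, so every component of $D$ meets $T^\circ$. Moreover $D$ is reduced, by Bertini's theorem and because two distinct points impose independent conditions on $G_0$.

Let $N'=\ker G_0|_N\subset N_0$. At a general point of a component of $D$, some $x^j$ is killed by $G_0$ and does not lie in the fibre of $N'$. So the determinant of the map of sheaves $N/N'\to G_0N$ vanishes along $D$, all subspaces being extended to saturated sheaves. Therefore $h(N)\geq h(N')+h(G_0N)+D\geq D$.
\end{proof}

The third lemma produces $\Gamma$ from its projections. Let $J\subset S^i_y$ have codimension less than $\binom{i+5}{5}$ in $S^i$. A variety of dimension at least $5$ imposes at least $\binom{i+5}{5}$ conditions on forms of degree $i$, so $\dim Z_\pi(J)\leq4$. For $q\geq5$, let $e(J,q)$ be the dimension of $Z_\pi(J)$ at $\pi(y)$, where $\pi$ is a general projection to $\PP^q$.

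\begin{lem}\label{lift}
We have $e(J,q+5)\leq e(J,q)$. If both are equal to $e$, there is a nonempty closed set $\Gamma\subset\PP^n$ of pure dimension $e$, determined by $(J,y,q)$, such that all its components contain $y$ and $\pi(\Gamma)\subset Z_\pi(J)$ for a general projection $\pi$ to $\PP^q$.
\end{lem}

\begin{proof}
We may work over $\mathbb C$. The inequality holds because a general projection from $\PP^{q+5}$ to $\PP^q$ is finite on a closed set of dimension at most $4$.

Assume equality. The forms of $J$ that come from $\PP^q$ make up a vector bundle over a dense open set of projections $\pi$. Let $Z\subset\PP^n$ be the common zero set of all of them. For general $\pi$ we have $\pi(Z)\subset Z_\pi(J)$, so $\dim Z\leq4$ and $\dim_yZ\leq e$. It suffices to prove that $\dim_yZ=e$. We can then take for $\Gamma$ the union of the $e$-dimensional components of $Z$ through $y$.

Consider the pairs $(\ell,v)$, where $\ell=(\ell_0,\dots,\ell_{q+5})$ is a general projection and $v\in\mathbb C^{q+6}$ lies in the cone over an $e$-dimensional component of $Z_\ell(J)$ through $\ell(y)$. Take an irreducible component of the closure of this set. It is invariant under $GL(q+6)$. Hence $(\ell,v_0,\dots,v_e)$ are local coordinates at a general point of it.

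Fix $a>e$. Let $I$ be a set of $q+1$ indices containing $0,\dots,e$ and $a$. The vector $v_I$ lies over a component of $Z_{\ell_I}(J)$ through $\ell_I(y)$, and this component has dimension at most $e$. So $v_a$ is an algebraic function of $(\ell_I,v_0,\dots,v_e)$. Any further index can be left out of $I$. Thus $v_a$ depends only on $\ell_a$, on $\ell_0,\dots,\ell_e$ and on $v_0,\dots,v_e$.

Put $x_a=\partial v_a/\partial\ell_a\in V$. Invariance under $(\ell_a,v_a)\mapsto(\ell_a+t\ell_{a'},v_a+tv_{a'})$ gives
$$v_{a'}=\ell_{a'}(x_a)\qquad\text{for all }a'.$$
For $a'>e$ with $a'\neq a$, differentiating with respect to $\ell_{a'}$ gives $x_{a'}=x_a$. Call this vector $x$. It satisfies $v=\ell(x)$, and it does not depend on $\ell_{e+1},\dots,\ell_{q+5}$. So $\pi(x)\in Z_\pi(J)$ for a Euclidean open set of projections $\pi=(\ell_5,\dots,\ell_{q+5})$. It follows that $x\in Z$.

We have shown that $\ell(Z)$ contains an $e$-dimensional variety through $\ell(y)$. For general $\ell$, the map $\ell|_Z$ is finite and $y$ is the only point of $Z$ over $\ell(y)$. Hence $\dim_yZ\geq e$.
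\end{proof}

\subsection{Towers of vertical distributions}

We now enlarge the setting of \S\ref{ein}. Consider the following equivariant data.
\begin{itemize}
\item A base $B=GL(V)\times B_0$, \'etale over the product of $S^d$ with a smooth variety of {\it parameters}.
\item A smooth projective morphism $\mathcal T\to B$ with connected fibres, with a map to the family $\mathcal Y$ such that the geometric generic fibre $T$ dominates $Y$. The parameters are constants on $T$.
\item Finitely many subbundles $y\subset\Lambda_a\subset V\otimes\cO_{\mathcal T}$ and subspaces $V_a\subset V$, the latter being among the parameters. We put $\Pi_a=\Lambda_a+V_a$, $s_a=\operatorname{rk}(\Lambda_a/y)$ and $u_a=\operatorname{codim}\Pi_a$.
\item A subspace $\cB\subset S^d_y$ which is a sum of spaces $PS^i_y$, where the forms $P\in S^{d-i}$ are among the parameters.
\end{itemize}
Let $\cD_0=\ker dy\subset T_{\mathcal T}$. Let $\cD_a$ be the kernel of the map
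\begin{equation}\label{second}
\cD_{a-1}\longrightarrow\Hom(\Lambda_a/y,V/\Pi_a)
\end{equation}
induced by the differential of $\Lambda_a$, and let $\cD$ be the last of these sheaves. We call the data a {\it tower} if the maps (\ref{second}) are generically surjective and $\cD\to T_B$ is generically injective.

Given a tower, let $\cF\subset\cD$ consist of the vectors along which the parameters are fixed. Generically, $\cF$ is the tangent space to the fibres of the map given by the parameters, $y$ and the $\Pi_a$. We regard it as a subspace of $S^d_y$ over $T$. Set
$$W=(\cF+\cB)^\perp\ni y^d,\qquad m=\dim W,\qquad u=\sum u_a,$$
$$\Delta=K_T+(n+1)H+\sum_a\bigl((u_a+s_a)h(\Lambda_a)-u_aH\bigr)+h(\cB)-h(\cF\cap\cB).$$
We always blow up so that the subspaces and Chow forms in use define subbundles. Their heights then commute with pullback, and further blow-ups do not affect whether a class such as $\Delta-\kappa H$ is effective.

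A {\it $\kappa$-tower} is a tower for which $\Delta-\kappa H$ is {\it not} effective. If $p_g(Y)=0$, the family $\mathcal Y$ itself is an $(n+1)$-tower with $m=n-k$ and $u=0$. Our aim is to decrease $\kappa$.

\begin{lem}\label{tower}
(i) $\Delta\geq h(W)$.

(ii) The pair $(y,W)$ is constant along the distribution $\cF\cap\cB$.

(iii) Add a parameter $P\in S^{d-i}$ and replace $\cB$ by $\cB'=\cB+PS^i_y$. Put $U=PW$. Then the new tower satisfies
$$W'\subset W,\qquad U^\perp\subset\Ann_i(W'),\qquad\Delta\geq\Delta'+h(U)-iH.$$
\end{lem}

\begin{proof}
(i) On $T$ we have $h(\Pi_a)\leq h(\Lambda_a)$. So the first Chern class of the target of (\ref{second}) is at most $(u_a+s_a)h(\Lambda_a)-u_aH$. The same bound holds for the image, which has full rank. Hence
$$\Delta\geq-c_1(\cD)+h(\cB)-h(\cF\cap\cB).$$
The sheaf $\cD$ embeds in the pullback of $T_B$, which is trivial on $T$. Thus $-c_1(\cD)\geq h(\cD)\geq h(\cF)$, and (\ref{heights}) gives $\Delta\geq h(\cF+\cB)=h(W)$.

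(ii) Near a general point, a leaf of $\cF$ is a submanifold of $S^d$ on which $y$ and $\cB$ are constant. Its projection to $S^d/\cB$ has constant rank, and the fibres are tangent to $\cF\cap\cB$. The space $(\cF+\cB)/\cB$ is the tangent space to the image, so it is constant along each fibre.

(iii) We have $W'=\ker P|_W\oplus\langle y^d\rangle$ and $y^i\in U$. So (\ref{generic}) gives $U^\perp\subset\Ann_i(W')$. Let $\mathcal G=(\cF\cap\cB')+\cB=(\cF+\cB)\cap\cB'$. Then $\mathcal G\cap PS^i_y=PU^\perp$ and $\mathcal G+PS^i_y=\cB'$. By (\ref{heights}),
$$h(\cF\cap\cB')+h(\cB)\geq h(\cF\cap\cB)+h(\mathcal G),\qquad h(\mathcal G)+iH\geq h(U)+h(\cB').$$
The sum of these inequalities is the assertion.
\end{proof}

\begin{prop}\label{alternative}
Consider a tower, and positive integers $i_1,\dots,i_5$ with
$$i_{\sigma+1}\geq50\,i_\sigma,\qquad30\,i_5\leq d,\qquad m<\tbinom{i_1+5}{5}.$$
Apply Lemma \ref{tower}(iii) successively with $i=i_1,\dots,i_5$. Denote by $W_\sigma$ and $\Delta_\sigma$ the data after $\sigma$ steps. Then one of the following holds.

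(1) $\Delta\geq(d-27i_5)H$.

(2) For some $\sigma\in\{2,\dots,5\}$ there is a closed set $\Gamma$ over $T$, determined by $(y,W_\sigma)$, of pure dimension $e\in\{1,\dots,4\}$, all of whose components contain $y$. If $\delta=\deg\Gamma$ and $p=\lfloor i_\sigma/10\rfloor$, then $p^e\delta\leq m$ and
\begin{align}
\Delta&\geq\Delta_\sigma+p^{e+1}c(\Gamma)-2i_\sigma H,\label{keep}\\
\Delta&\geq p^{e+1}c(\Gamma)-2i_{\sigma-1}H.\label{stop}
\end{align}
\end{prop}

\begin{proof}
Let $P_\sigma$ be the new parameters. Put $U_\sigma=P_\sigma W_{\sigma-1}$, where $W_0=W$, and $J_\sigma=\Ann_{i_\sigma}(W_\sigma)$. The space $J_\sigma$ vanishes at $y$ and contains $U_\sigma^\perp$, so its codimension is at most $m$. It also contains the multiples of $J_{\sigma-1}$ of degree $i_\sigma$. With $e_\sigma=e(J_\sigma,5\sigma)$, Lemma \ref{lift} gives
$$e_\sigma\leq e(J_\sigma,5\sigma-5)\leq e_{\sigma-1}\leq4.$$
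Note also that $i_1+\dots+i_\sigma\leq2i_\sigma$.

Suppose that $e_5=0$. Apply Lemma \ref{drop} with $U=W_5$, $J=J_5$, $\Gamma=y$, $q=25$ and $p=d-25i_5$. It gives $h(W_5)\geq(d-25i_5)H$, and (1) follows from Lemma \ref{tower}.

Otherwise $e_{\sigma-1}=e_\sigma=e\geq1$ for some $\sigma$. Let $q=5\sigma-5\leq20$, and let $\Gamma$ be given by Lemma \ref{lift} for $J_\sigma$. We apply Lemma \ref{drop} with $U=U_\sigma$ and $J=J_{\sigma-1}$. Condition (a) holds because $U_\sigma^\perp\subset J_\sigma$. Condition (b) holds because $Z_\pi(J_{\sigma-1})$ contains $\pi(\Gamma)$ and has dimension $e$ at $\pi(y)$. Finally $5p+20i_{\sigma-1}\leq i_\sigma$. We obtain $p^e\delta\leq m$ and $h(U_\sigma)\geq p^{e+1}c(\Gamma)$. Lemma \ref{tower} now gives (\ref{keep}). It also gives (\ref{stop}), since $\Delta_{\sigma-1}\geq h(W_{\sigma-1})\geq h(U_\sigma)$.
\end{proof}

Here is the exchange of $c(\Gamma)$ for $H$.

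\begin{prop}\label{exchange}
Consider a tower and a closed set $\Gamma$ determined by $(y,W)$, of pure dimension $e\in\{1,\dots,4\}$ and degree $\delta$, all of whose components contain $y$. Suppose that $\Delta-\kappa H+\mu\,c(\Gamma)$ is not effective. Let $g\geq1$ satisfy $u+g+4\delta\leq n$, and assume
$$\mu>64g\quad\text{if }e=1,\qquad\qquad\mu>32(g+4\delta)\quad\text{if }e\geq2.$$
Then there is a $(\kappa-g)$-tower with $m'\leq m+4g\delta$ and $u'\leq u+g+3\delta$.
\end{prop}

\begin{proof}
Pull the tower back to the field of definition of a geometric component of $\Gamma$, and replace $\Gamma$ by that component. This does not increase $\delta$. By Lemma \ref{chow}(iii),
\begin{equation}\label{noneff}
\Delta-\kappa H+(\mu-1)c(\Gamma)\quad\text{is not effective.}
\end{equation}
Let $\Lambda$ be the span of $\Gamma$, of rank $r+1$, and let $L=h(\Lambda)$. We have $r\leq\delta+e-1\leq4\delta$. By Lemma \ref{tower}(ii), $\Lambda$ is constant along $\cF\cap\cB$. Define
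$$(s,\rho)=\begin{cases}(r,\ g)&\text{if }e\geq2\text{ or }r\leq g,\\(g,\ 3\delta-r)&\text{if }e=1\text{ and }r>g.\end{cases}$$
In both cases $u+r+\rho\leq n$.

\smallskip
{\it The new tower.} Add as a parameter a subspace $V'\subset V$ of dimension $n-r-\rho$. Pass to the Grassmann bundle $\mathcal T'$ of the spaces $y\subset\Lambda'\subset\Lambda$ with $\dim\Lambda'/y=s$. Append $(\Lambda',V')$ to the list of the $(\Lambda_a,V_a)$, and keep $\cB$. The space $\Pi'=\Lambda'+V'$ has codimension $\rho+r-s\leq g+3\delta$, which gives the bound on $u'$.

We check at a general point that this is a tower. Let $\xi\in\operatorname{End}(V)$ kill $y$ and have image in $\bigcap_a\Pi_a$, the intersection of the old spaces. By equivariance, the tangent vector defined by $\xi$ lies in all the old kernels $\cD_a$, formed on $\mathcal T'$. Its image in $\Hom(\Lambda'/y,V/\Pi')$ is induced by $\xi$. Since $V'$ is general and $\dim V'\geq u$, we have $\bigcap_a\Pi_a+V'=V$. So the new map (\ref{second}) is surjective. It is injective on the tangent space $\Hom(\Lambda'/y,\Lambda/\Lambda')$ to the Grassmannian, because $\Lambda\cap V'=0$. Hence the new sheaf $\cD'$ injects into the tangent space of the base.

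The same description shows that $\cF'\subset S^d$ is the kernel of the map
$$\cF\longrightarrow\Hom\bigl(\Lambda'/y,\ V/(\Lambda+V')\bigr)$$
induced by the differential of $\Lambda$. Therefore $m'\leq m+s\rho\leq m+4g\delta$. This map kills $\cF\cap\cB$, so
$$\cF'\cap\cB=\cF\cap\cB.$$

{\it The class $\Delta'$.} Let $\zeta=h(\Lambda')-H$ be the Pl\"ucker class of the Grassmann bundle. We have $K_{T'}=K_T-(r-s)\zeta-s(h(\Lambda')-L)$. The new summand in the definition of $\Delta'$ is $(\rho+r-s)\zeta+s\,h(\Lambda')$, and the other terms are unchanged. Hence
$$\Delta'=\Delta+\rho\zeta+sL.$$
Suppose that $\Delta'-(\kappa-g)H\geq0$.

If $(s,\rho)=(r,g)$, then $\zeta=L-H$, and so $\Delta-\kappa H+(g+r)L\geq0$. By Lemma \ref{chow}(i) and the assumption on $\mu$, we have $(g+r)L\leq(\mu-1)c(\Gamma)$. This contradicts (\ref{noneff}).

In the other case, the direct image of $\cO(\rho\zeta)$ on $T$ is a direct summand of $(\Sym^\rho E)^{\otimes g}$, where $E=(\Lambda/y)^*$. Applying Lemma \ref{convert} $g$ times, we find
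$$0\leq\Delta-(\kappa-g)H+gL+g\bigl(9c(\Gamma)-2L-H\bigr)\leq\Delta-\kappa H+9g\,c(\Gamma).$$
This again contradicts (\ref{noneff}).
\end{proof}

\subsection{Proof of Proposition A}

Put $\gamma=50^{-6}$ and $M=10^{244}$. Choose a constant $A$ large with respect to $M$, and then $C$ large with respect to $A$. Let
$$\beta_0=\lceil A(n-k)^{1/5}\rceil\leq b.$$
Since $n$ is large, there are integers $\beta_0<\beta_1<\dots<\beta_l=\lfloor(1-4/M)n\rfloor$ whose successive ratios lie in $[M,M^2]$. Set
$$\kappa_t=n+1+\beta_0-\beta_t\leq d-\beta_t.$$
We claim that for $0\leq t\leq l$ there is a $\kappa_t$-tower with
\begin{equation}\label{induction}
m\leq(n-k)(\beta_t/\beta_0)^{11/10},\qquad u\leq\beta_1+\dots+\beta_t+3t\,n^{9/10}/\gamma.
\end{equation}
For $t=0$ we take the family itself. Note that (\ref{induction}) implies
\begin{equation}\label{size}
m\leq(\beta_t/A)^5\qquad\text{and}\qquad m\leq\beta_t\,n^{9/10}.
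\end{equation}

Assume the claim for some $t<l$. Apply Proposition \ref{alternative} with $i_\sigma=50^\sigma\lfloor\beta_t/50^7\rfloor$; its hypotheses hold by (\ref{size}), as $A$ is large. Case (1) is excluded, because $d-27i_5\geq d-\beta_t\geq\kappa_t$. So we are in case (2), with $p\geq\gamma\beta_t$ and $\delta\leq m/p\leq n^{9/10}/\gamma$. By (\ref{keep}), the class
$$\Delta_\sigma-(\kappa_t+\beta_t)H+p^{e+1}c(\Gamma)$$
is not effective.

We apply Proposition \ref{exchange} to the tower obtained after $\sigma$ steps, with $\mu=p^{e+1}$ and $g=\beta_{t+1}$. Its hypotheses are checked as follows. Since $g\leq M^2\beta_t$ and $\beta_t\geq A$, we have $64g<p^2$. If $e\geq2$, then (\ref{size}) also gives
\begin{equation}\label{five}
128\,\delta\leq128\,m/p^2<p^3/2.
\end{equation}
Finally,
$$u+g+4\delta\leq\frac{M}{M-1}\,\beta_l+O(n^{9/10}\log n)\leq n.$$
Since $\kappa_t+\beta_t-g=\kappa_{t+1}$, we obtain a $\kappa_{t+1}$-tower. It satisfies the required bound on $u$, and
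$$m'\leq m\Bigl(1+\frac{4g}{\gamma\beta_t}\Bigr)\leq m\Bigl(\frac{g}{\beta_t}\Bigr)^{11/10},$$
because $1+4/\gamma\leq M^{1/10}$. This proves the claim.

\smallskip
Let $\epsilon_5=10^{-3}$ and $\epsilon_{\sigma-1}=\epsilon_\sigma^3$, so that $\epsilon_1=10^{-243}$. The last tower has $\kappa_l\leq5n/M\leq\epsilon_1n$ and $m\leq n^{19/10}$. Apply Proposition \ref{alternative} to it with $i_\sigma=\lfloor\epsilon_\sigma n\rfloor$. Case (1) is again excluded. In case (2), $p$ is at least a fixed positive multiple of $n$. So the inequality $p^e\delta\leq n^{19/10}$ forces $e=1$ and $\delta\leq n/10$.

Suppose that no component of $\Gamma$ lies in $X$. Then (\ref{stop}) and Lemma \ref{chow}(ii) give $\Delta\geq(\lfloor p^2/d\rfloor-2i_{\sigma-1})H$. Since $d<2n$,
$$\lfloor p^2/d\rfloor-2i_{\sigma-1}\geq\frac{\epsilon_\sigma^2n}{300}-2\epsilon_\sigma^3n\geq\epsilon_\sigma^3n\geq\kappa_l.$$
This is impossible in a $\kappa_l$-tower. So some component of $\Gamma$ is a small curve of $X$ through $y$. As $T$ dominates $Y$, Proposition A follows.\hfill$\Box$

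\section{The geometry of small curves}

\subsection{A dimension count}

Recall that we may assume $b\geq1000$.

\begin{lem}\label{small}
On a general hypersurface of degree $d$:

(i) every small curve is a rational normal curve of degree at most $n/b$;

(ii) the small curves through any given point are finite in number, and their total degree is at most $n/b$;

(iii) any linear space of dimension at most $n/b$ contains only finitely many small curves of the hypersurface.
\end{lem}

\begin{proof}
Let $\Gamma$ be a reduced connected curve of degree $\delta\leq n/10$ spanning a $\PP^r$, and put $a=\delta-r\geq0$. A general hyperplane section spans a $\PP^{r-1}$, so it imposes at least $\min(\delta,r+j-1)$ conditions on forms of degree $j\geq1$. Summing over $j$, we see that $\Gamma$ imposes at least $1+d\delta-\binom{a+1}{2}$ conditions on $S^d$, and that its arithmetic genus is at most $\binom{a+1}{2}$.

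Suppose that $\Gamma$ is irreducible. It is determined by its span, its normalization with a line bundle, and $r+1$ sections of this bundle. So it depends on at most
$$(r+1)(n-r)+4\tbinom{a+1}{2}+(r+1)(\delta+1)$$
parameters. The same bound holds if $\Gamma$ is a union of rational normal curves through one point. Indeed, $\Gamma$ is then the image of copies of $\PP^1$ glued at one point with independent tangents, and the line bundle on this curve has no moduli and has $\delta+1$ sections.

In either case, if such a curve lies on the general hypersurface, comparing the two counts gives
$$b\delta+a\bigl(n-r-\tfrac52(a+1)\bigr)\leq n.$$
The bracket is at least $n/2$, so $a\leq1$. If $a=1$ we get $b\delta\leq\delta+4$, which is false. Thus $a=0$ and $\delta\leq n/b$. This proves (i). It also proves (ii), by adding the curves through the point one at a time.

A union of rational normal curves of total degree $\delta\leq n/10$ spanning a $\PP^r$, connected or not, depends on at most $(r+1)(n-r+2\delta)$ parameters. It imposes at least $d\delta-\binom{\delta}{2}$ conditions. So it lies on the general hypersurface only if $\delta\leq2(r+1)$. If (iii) failed, we could form such a union with $n/20\leq\delta\leq n/10$ and $r\leq n/b$, which violates this inequality.
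\end{proof}

\subsection{Proof of Proposition B}

The first assertion is Lemma \ref{small}(i). Suppose that the image of $Y$ lies in the union of the small curves of $X$ but is not covered by small curves. We show that $K_Y\geq0$.

Let $\Gamma$ be the union of the small curves of $X$ through the generic point $y$. By Lemma \ref{small}(ii) it is a curve over $Y$, and its span $\Lambda$ has rank $r+1$ with $r\leq n/b$. After a blow-up, $\Lambda$ defines an equivariant morphism from $\mathcal Y$ to the Grassmannian. This morphism is generically finite on $Y$. Otherwise, by Lemma \ref{small}(iii), the components of its general fibres would map onto small curves, and these would cover the image of $Y$.

Now let $\cF$ be the kernel of the differential of this morphism. It embeds in $S^d\otimes\cO_Y$; put $W=\cF^\perp$. As in (\ref{adj}),
\begin{equation}\label{adjG}
K_Y+(n+1)h(\Lambda)\geq h(W),\qquad\dim W\leq(r+1)(n-r).
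\end{equation}
Let $i=\lfloor n/10\rfloor$ and $j=4i$. Choose general constant forms $P_1\in S^{d-i}$ and $P_2\in S^{d-j}$, and set
$$N=\ker P_1|_W,\qquad U=P_2N,\qquad J=\Ann_i(N).$$
We check the hypotheses of Lemma \ref{drop} with $q=2$ and $p=i$.

By (\ref{generic}), $J$ has codimension at most $\dim W<\binom{i+2}{2}$. So $Z_\pi(J)\neq\PP^2$. Since $JS^{j-i}\subset U^\perp$, condition (b) will follow from (a).

To prove (a), let $\Gamma_1$ be a component of $\Gamma$, of degree $\delta_1$, with parametrization $f:\PP^1\to\PP(\Lambda)$. Let $F$ be the equation of $X$. Along a leaf of $\cF$ the space $\Lambda$ is fixed and $F\circ f=0$. Hence every $G\in\cF$ satisfies $G\circ f=-dF(\dot f)$, where $\dot f$ is an $(r+1)$-tuple of binary forms of degree $\delta_1$. So the restriction $R$ of $N^\perp=\cF+P_1S^i$ to $\Gamma_1$ satisfies
$$\dim R\leq(r+1)(\delta_1+1)+\delta_1i+1\leq\delta_1(d-j).$$
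The zeros of $P_2$ on $\Gamma_1$ are $\delta_1(d-j)$ general points, so no nonzero element of $R$ is divisible by $P_2$. If $\theta\in U^\perp$, then $P_2\theta\in N^\perp$, and therefore $\theta$ vanishes on $\Gamma_1$. This proves (a).

Lemmas \ref{drop} and \ref{chow}(i) now give
$$h(W)\geq h(U)\geq i^2c(\Gamma)\geq32(n+1)c(\Gamma)\geq(n+1)h(\Lambda).$$
By (\ref{adjG}), $K_Y\geq0$. This proves Proposition B, and with it the Theorem.\hfill$\Box$

\begin{rmk}\label{limit}
The exponent $1/5$ is dictated by (\ref{five}), in the case where $\Gamma$ is a surface. Such a surface contributes $p^3c(\Gamma)$, while the exchange costs about $r\,c(\Gamma)$, and $r$ can be of the order of $(n-k)/p^2$. For curves, Lemma \ref{convert} removes the dependence on $r$; without it the exponent would be $1/3$. We do not know a substitute for that lemma in higher dimension.
\end{rmk}

\end{document}
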